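\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\BB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\DD}{\mathfrak D}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\AH}{\operatorname{AH}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\st}[1]{\vskip 1mm\noindent{\bf #1}\ }
\begin{document}
\title{Galois groups of polynomials over local fields in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
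\keywords{local field, Galois group, wild ramification, prime ideal decomposition, polynomial time}
\subjclass[2020]{Primary 11Y40; Secondary 11S15, 11S20, 11Y16}

\begin{abstract}
We give a deterministic algorithm that computes the Galois group of any separable polynomial over a local field, as a permutation group, together with its inertia subgroup and a Frobenius element. The running time is polynomial in the size of the input and in the residue characteristic, which is at most the degree whenever there is wild ramification. This answers a question of H. W. Lenstra. As an application, the decomposition of a wild prime in the normal closure of a number field is obtained in polynomial time, although this closure may have exponential degree.
\end{abstract}

\maketitle

\section{Introduction}

The behaviour of a prime $p$ in a number field is governed by two permutation groups, the decomposition group and the inertia group. They are the Galois group of a defining polynomial over $\Q_p$, and its inertia subgroup. Their orbits give the ramification indices and residual degrees of the primes above $p$. These numbers are found very efficiently by the algorithm of Gu\`ardia, Montes and Nart \cite{GMN}, and polynomials over local fields can be factored in polynomial time, up to factorization over finite fields \cite{CG,Pau,GNP,BNS}.

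Much less is known about the groups themselves. In his survey \cite[\S3]{Len}, H. W. Lenstra asks for the complexity of determining Galois groups over local fields. He points out that factorization does not settle the matter, because the group may be very large even for an irreducible polynomial. The tamely ramified case is classical. Greve and Pauli \cite{GP} treat Eisenstein polynomials whose ramification polygon has one side, and Greve extended this to two sides (see \cite[\S1.2]{Dor}). Jones and Roberts \cite{JR} use resolvents in small degrees, and Doris \cite{Dor} has developed a general resolvent method. To our knowledge, no published algorithm runs in polynomial time, even for Eisenstein polynomials over $\Q_2$.

In this paper we solve the problem for all separable polynomials, irreducible or not, over finite extensions of $\Q_p$ and of $\Fp((u))$. For a polynomial of degree $n$ we compute generators of the Galois group and of the inertia group, as subgroups of $S_n$, in deterministic time polynomial in $p$ and in the size of the input (Theorem \ref{main}). Wild ramification only occurs for $p\le n$, so the dependence on $p$ is harmless in all the cases that were open.

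The algorithm constructs no splitting field and no resolvent. It produces elements of the group directly. The wild part of the problem is encoded in a cover of the affine line whose group is a $p$-group. We extend this cover to the plane, in such a way that it becomes cyclic, with an explicit generator $g$, on the second axis. We also ask that a certain family of Frobenius elements act trivially. These conditions prevent the group from growing, so that $g$ belongs to the original group. The main point is to find a family for which the conditions reduce, entry by entry, to invertible linear systems of polynomial size.

Several ingredients are borrowed. The passage from a local field to the line is the canonical extension of Katz and Gabber \cite{Kat}, and the passage to characteristic $p$ is due to Krasner and Deligne \cite{Del}. Frobenius lifts attached to uniformizers are familiar from non-abelian local class field theory \cite{KdS}. For groups of nilpotency class less than $p$, explicit generators are provided by Abrashkin's nilpotent Artin--Schreier theory \cite{Abr}, which rests on the Campbell--Hausdorff formula. Our construction has no restriction on the class.

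The paper is organized as follows. Section 2 collects some facts on covers defined by unipotent matrices. Section 3 contains the construction of the generators (Theorem \ref{generators}). The tame part of the splitting field of a reducible polynomial may itself have superpolynomial degree, and in section 4 we show how to avoid it. In section 5 we pass from polynomials to matrices and prove the main theorem. Section 6 summarizes the algorithm.

\section{Unipotent matrices and their monodromy}

We fix a finite field $k$ of degree $d$ over $\Fp$, with trace $\Tr\colon k\to\Fp$. We denote by $\varphi$ the $p$-th power map, applied entrywise to matrices, and we put $\wp(y)=y^p-y$. Let $U_n(R)$ be the group of upper unitriangular matrices over a ring $R$. The \emph{level} of the entry $(i,j)$, $i<j$, is $j-i$. A unitriangular matrix with polynomial entries has \emph{slope} $\le D$ if its entries of level $r$ have total degree at most $rD$, for all $r$. Throughout, $n\ge2$ and $D\ge1$ are integers.

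A \emph{character} is a continuous homomorphism to $\Fp$. We recall that a closed subgroup of a pro-$p$ group is the whole group if no nonzero character vanishes on it. We write $E=k((\pi))$ and $x=1/\pi$.

\subsection{Monodromy groups and their characters}
Let $R$ be a field of characteristic $p$ or a polynomial ring over $k$, and let $A\in U_n(R)$. The equation
$$\varphi(Y)=AY,\qquad Y\in U_n,$$
is a tower of Artin--Schreier equations, and it defines a finite \'etale cover of $\operatorname{Spec}R$. A solution $Y$ gives a homomorphism $\rho_A$ from the fundamental group to $U_n(\Fp)$, by $\sigma(Y)=Y\rho_A(\sigma)$. Its image is the \emph{monodromy group} $G(A)$. For $n=2$ and $A_{12}=f$ we get a character $\chi_f$, and $f\mapsto\chi_f$ identifies $R/\wp R$ with the group of all characters.

A matrix over a polynomial ring is \emph{pointed} if its value at the origin is $1$. In this case we always use the unique power series solution $Y_A$ with $Y_A(0)=1$. Thus $G(A)$ is a well defined subgroup of $U_n(\Fp)$, and if $R=k[t,s]$ it contains $G(A(t,0))$ and $G(A(0,s))$. If two pointed matrices $A,A'$ agree in levels $<r$, then so do $\rho_A,\rho_{A'}$, and for $j-i=r$,
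\begin{equation}\label{central}
(\rho_{A'})_{ij}=(\rho_A)_{ij}+\chi_f,\qquad f=A'_{ij}-A_{ij}.
\end{equation}

A polynomial is \emph{reduced} if none of its monomials is a $p$-th power; in particular, it has no constant term. The origin splits completely in the cover of a pointed matrix $A$. Hence, every character of $G(A)$ is $\chi_f$ for a unique reduced $f$.

Let $\Omega_k$ be the largest pro-$p$ Galois extension of $k(t)$ inside $k((t))$ that is unramified over the affine line, and let $\Gamma_k$ be its group. For a pointed $A\in U_n(k[t])$ we regard $\rho_A$ as a representation of $\Gamma_k$. The characters of $\Gamma_k$ are the $\chi_f$ with $f\in k[t]$ reduced. Moreover, $\Gamma_k$ is a free pro-$p$ group. In fact, the pro-$p$ fundamental group of the line is free, because $H^2_{\text{\'et}}(\mathbb A^1_k,\Fp)=0$, and $\Gamma_k$ is obtained from it by killing the Frobenius element at the origin, which is part of a basis.

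\begin{lemma}\label{local}
Let $A\in U_n(k[x])$.
\begin{itemize}
\item[a)] The monodromy groups of $A$ over $k[x]$ and over $E$ coincide.
\item[b)] If $A'\in U_{n'}(k[x])$ and $C$ is a matrix over $E$ with $\varphi(C)A=A'C$, then $C$ has entries in $k[x]$.
\end{itemize}
\end{lemma}

\begin{proof}
If $y\in E$ and $\wp(y)\in k[x]$, then $y\in k[x]$. Hence, a character that vanishes on the local group is zero, and this proves a). In b), $\wp(C_{ij})$ is a polynomial over $k[x]$ in entries of $C$ with a smaller value of $j-i$, and we conclude by induction.
\end{proof}

We use the upper numbering of the ramification groups $G_K^u$ of a local field $K$. The valuation $v_K$ is normalized on $K$. Let $L/K$ be a finite separable extension with different $\DD$, and let $n_u$ be the common length of the orbits of $G_K^u$ on the embeddings of $L$. The conductor-discriminant formula \cite[Ch.~VI]{Ser} reads
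\begin{equation}\label{different}
v_K(\DD)=\int_{-1}^\infty(1-1/n_u)\,du.
\end{equation}
In particular, all breaks of $L/K$ are at most $2v_K(\DD)-1$.

\begin{lemma}\label{breaks}
If $A\in U_n(k[x])$ has slope $\le D$, then $\rho_A(G_E^u)=1$ for $u>n^3D$.
\end{lemma}

\begin{proof}
By induction on the level, $v_E(Y_{ij})\ge-(j-i)D/p$. Adjoin the entries of $Y$ to $E$ by increasing level; each step has degree $1$ or $p$. Let $\theta$ be the product of the $Y_{ij}^{p-1}$ over the steps of degree $p$. In such a step $Y_{ij}^{p-1}$ has trace $-1$, so $\theta$ has trace $\pm1$ in $E(Y)/E$. Thus $\theta\notin\pi\DD^{-1}$, and $v_E(\DD)<1-v_E(\theta)\le1+n^3D/6$. Now apply (\ref{different}).
\end{proof}

Let $\AH(X)=\exp(\sum_{i\ge0}X^{p^i}/p^i)\in\Z_p[[X]]$ be the Artin--Hasse series.

\begin{lemma}\label{cyclic}
Let $Z$ be a strictly upper triangular matrix over $\Fp$, and let $g=\AH(Z)$. The monodromy group of $\AH(sZ)$ over $k[s]$ is generated by $g$, and a character $\psi$ of this group is $\chi_f$ with $f=\psi(g)s$.
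\end{lemma}

\begin{proof}
The solution $Y$ lies in the commutative ring $k[[s]][Z]$. Let $s_0$ be a closed point of the line, with residue field $\F_{p^r}$, and let $T\in\Z_p$ be the trace of its Teichm\"uller lift. By Dwork's identity, which is immediate from the definition of $\AH$, the Frobenius element at $s_0$ is $\prod_{i<r}\AH(s_0^{p^i}Z)=g^T$. Also, $T$ reduces modulo $p$ to the value of $\chi_s$ at this element. Both claims follow from Chebotarev's theorem.
\end{proof}

\subsection{The Frobenius matrix attached to a uniformizer}\label{secfrob}
For $f\in E$ and $u\in E^*$, consider the residue pairing $\langle f,u\rangle=\Tr\operatorname{res}(f\,du/u)$, which is bilinear. If $\varpi$ is a uniformizer, $\langle f,\varpi\rangle$ is the trace of the constant term of the $\varpi$-adic expansion of $f$. Hence, the pairing vanishes for $f\in\wp E$. If $f=\sum_{l\le w}f_lx^l$, $w\ge1$ and $\beta\in k$, then
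\begin{equation}\label{pairing}
\langle f,1-\beta\pi^w\rangle=-w\Tr(\beta f_w).
\end{equation}

Let $A\in U_n(E)$ and let $\varpi$ be a uniformizer. There are unique matrices $B\in U_n(k[1/\varpi])$ and $C\in U_n(k[[\varpi]])$ such that $C\equiv1\pmod\varpi$ and $AC=\varphi(C)B$. In fact, this equation says that
\begin{equation}\label{recursion}
B_{ij}+\wp(C_{ij})=A_{ij}+\sum_{i<l<j}\left(A_{il}C_{lj}-\varphi(C_{il})B_{lj}\right).
\end{equation}
If $S^+$ is the part of the right-hand side with positive exponents, then $C_{ij}=-\sum_{l\ge0}\varphi^l(S^+)$, and $B_{ij}$ is the remaining part. Let $B_0\in U_n(k)$ be the constant term of $B$. We define
$$\Phi_\varpi(A):=\varphi^{d-1}(B_0)\cdots\varphi(B_0)B_0.$$
This construction commutes with direct sums.

\begin{lemma}\label{frobenius}\quad
\begin{itemize}
\item[a)] The entries of level $r$ of $\Phi_\varpi(A)$ depend only on the levels $\le r$ of $A$. Adding $f$ to an entry of level $r$ of $A$ adds $\langle f,\varpi\rangle$ to the same entry of $\Phi_\varpi(A)$, and changes no other entry of level $\le r$.
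\item[b)] If $\Phi_\varpi(A)$ vanishes in levels $<r$, its entries of level $r$ lie in $\Fp$.
\item[c)] If $A\in U_n(k[x])$ has slope $\le h$, the entries of level $r$ of $\Phi_\varpi(A)$ depend only on $\varpi/\pi$ modulo $\pi^{rh+1}$. They can be computed in time polynomial in $n,h,p,d$.
\item[d)] If $\Phi_\varpi(A)=1$, then $\langle f,\varpi\rangle=0$ for all $f\in E$ such that $\chi_f$ factors through $G(A)$.
\end{itemize}
\end{lemma}

\begin{proof}
Item a) is clear from (\ref{recursion}), and b) follows from $\varphi(\Phi_\varpi(A))=B_0\Phi_\varpi(A)B_0^{-1}$.

Suppose that $\varpi/\pi$ is known modulo $\pi^{b+1}$. By induction, the series of level $r$ in (\ref{recursion}) have valuation at least $-rh$ and are known modulo $\varpi^{b+1-rh}$; note that $\varphi$ is only applied to series with positive exponents. This proves c).

Let us prove d). The matrices $A,B$ define the same cover over $E$. By Lemma \ref{local} a), applied to the variable $1/\varpi$, we have $f\equiv f'\pmod{\wp E}$, where $f'\in k[1/\varpi]$ and $\chi_{f'}$ is a character of the monodromy group of $B$ over $k[1/\varpi]$. Any solution of $\varphi(Y)=B_0Y$ satisfies $\varphi^d(Y)=\Phi_\varpi(A)Y=Y$. Hence, the point $1/\varpi=0$ splits completely in the cover of $B$, and therefore in that of $f'$. This means that the constant term of $f'$ has trace zero.
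\end{proof}

\section{Computable generators of the wild inertia group}

In this section we prove the following result. We write $f_a$ for the coefficient of $t^a$ in $f\in k[t]$.

\begin{theorem}\label{generators}
Given $k,n,D$, there are elements $\gamma_{a,\beta}\in\Gamma_k$, indexed by $\beta\in k$ and the positive integers $a$ prime to $p$, which tend to $1$ as $a\to\infty$ and have the following properties.
\begin{itemize}
\item[a)] $\chi_f(\gamma_{a,\beta})=\Tr(\beta f_a)$ for every reduced $f\in k[t]$ of degree at most $a$.
\item[b)] If $A\in U_n(k[t])$ is pointed and has slope $\le D$, then $\rho_A(\gamma_{a,\beta})$ vanishes in all levels $r$ with $rD<a$.
\item[c)] For these matrices $A$, we can compute $\rho_A(\gamma_{a,\beta})$ in time polynomial in $n,D,p,d$.
\end{itemize}
\end{theorem}

By a), if $\beta$ runs through a basis of $k$ over $\Fp$, the $\gamma_{a,\beta}$ form a basis of the free pro-$p$ group $\Gamma_k$. By b), those with $a<nD$ suffice to generate $G(A)$. For the proof we need some auxiliary results. We put $\Delta=n^3D$.

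\subsection{A test curve}
Let $M\equiv1\pmod p$ be a positive integer, and let $M'=M+2p-1$, a multiple of $p$. Consider the homomorphism
$$\iota\colon k[t,s]\longrightarrow k[x]\subset E,\qquad s\mapsto x^M,\quad t\mapsto x^{M'}+x^{M'-1}.$$
The \emph{weight} of a reduced monomial $\om=t^as^b$ is
$$w(\om)=\begin{cases}aM'+bM,&\text{if }p\nmid b,\\ aM'+bM-1,&\text{if }p\mid b.\end{cases}$$
It is prime to $p$. The smallest weight is $w(s)=M$.

\begin{lemma}\label{curve}
Suppose $2p\delta<M$. The reduced monomials of degree at most $\delta$ have different weights, and they satisfy $\lfloor w(\om)/M\rfloor=\deg\om$. Let $f\ne0$ be reduced of degree at most $\delta$, and let $\alpha t^as^b$ be its term of largest weight $w$. Then $\iota(f)$ is congruent modulo $\wp k[x]$ to a polynomial of degree $w$, with leading coefficient $\alpha$ if $p\nmid b$, and $a\alpha$ if $p\mid b$.
\end{lemma}

\begin{proof}
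The first claims follow from $aM'+bM=M(a+b)+(2p-1)a$, since $p\mid b$ implies $p\nmid a$. With $l=aM'+bM$ we have $\iota(t^as^b)=x^l+ax^{l-1}+\cdots$. If $p\mid b$, then $p\mid l$, and $\alpha x^l$ is congruent to a term of degree $l/p<l-1$.
\end{proof}

\begin{corollary}\label{degree}
Let $\mathbf A$ be a direct sum of any finite number of pointed matrices in $U_n(k[t,s])$ of slope $\le D$. If $f$ is reduced and $\chi_f$ is a character of $G(\mathbf A)$, then $\deg f\le\Delta$.
\end{corollary}

\begin{proof}
Take $M>2p\deg f$. By Lemma \ref{curve}, the break of $\chi_{\iota(f)}$ is at least $M\deg f$. The image under $\iota$ of each summand has slope $\le M'D$, so this break is at most $n^3M'D$ by Lemma \ref{breaks}. Now let $M\to\infty$.
\end{proof}

From now on we take $M=2p\Delta+1$, and we omit $\iota$ in the expressions $\langle f,u\rangle$ and $\Phi_\varpi(A)$.

\subsection{A family of uniformizers}
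A reduced monomial is \emph{mixed} if it is divisible by $ts$. Fix a basis of $k$ over $\Fp$. The number of pairs formed by a mixed monomial of degree at most $\delta$ and an element of this basis is
$$I(\delta)=d\left(\binom\delta2-\binom{\lfloor\delta/p\rfloor}2\right).$$
This function is nondecreasing and superadditive:
\begin{equation}\label{super}
I(\delta)+I(\delta')\le I(\delta+\delta').
\end{equation}
In fact, let $b=\lfloor\delta/p\rfloor$, $b'=\lfloor\delta'/p\rfloor$. If $\lfloor(\delta+\delta')/p\rfloor=b+b'$, the inequality amounts to $\delta\delta'\ge bb'$. Otherwise it amounts to $\delta\delta'\ge bb'+b+b'$, and in this case $\delta\ge2b+1$, $\delta'\ge2b'+1$.

List these pairs as $(\om_i,\beta_i)$, $1\le i\le I(\Delta)$, by nondecreasing degree, so that $i\le I(\deg\om_i)$. Put $u_i=1-\beta_i\pi^{w(\om_i)}$. Let $\varpi_0$ be a uniformizer such that
\begin{equation}\label{admissible}
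\varpi_0\equiv\pi\pmod{\pi^2},\qquad\langle s,\varpi_0\rangle=-1.
\end{equation}
For every integer $c\ge0$ we define
$$\varpi_c:=\varpi_0\prod_{i=1}^{I(\Delta)}u_i^{\binom ci}.$$

Let $\PP_l$ be the $k$-space of functions of $c$ spanned by $\binom c0,\dots,\binom cl$. These functions are linearly independent, and an element of $\PP_l$ is determined by its values at $0,\dots,l$. We have $\PP_l\PP_{l'}\subset\PP_{l+l'}$. It is essential for us that Frobenius does not raise this degree: $\varphi(\PP_l)=\PP_l$.

For $1\le\delta\le\Delta$, let $W_\delta$ be the sum of $\Fp s$ and the $k$-space spanned by the mixed monomials of degree at most $\delta$.

\begin{lemma}\label{family}\quad
\begin{itemize}
\item[a)] Let $f\ne0$ be reduced of degree at most $\Delta$. If $\langle f,u_i\rangle=0$ for all $i$, then the monomial of $f$ of largest weight is not mixed.
\item[b)] The map $f\mapsto(c\mapsto\langle f,\varpi_c\rangle)$ is a bijection between $W_\delta$ and the $\Fp$-valued functions in $\PP_{I(\delta)}$.
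\item[c)] If $A\in U_n(k[t,s])$ has slope $\le D$, every entry of level $r$ of $\Phi_{\varpi_c}(A)$ belongs to $\PP_{I(rD)}$, as a function of $c$.
\end{itemize}
\end{lemma}

\begin{proof}
Item a) follows from Lemma \ref{curve} and (\ref{pairing}). We have
\begin{equation}\label{mahler}
\langle f,\varpi_c\rangle=\langle f,\varpi_0\rangle+\sum_i\binom ci\langle f,u_i\rangle.
\end{equation}
For $f\in W_\delta$, the terms with $i>I(\delta)$ vanish, again by Lemma \ref{curve} and (\ref{pairing}). Thus the map of b) is well defined. If $f$ is in its kernel, then $f\in\Fp s$ by a), and $f=0$ by (\ref{admissible}). Both spaces have dimension $I(\delta)+1$ over $\Fp$, and b) follows.

Let us prove c). The function $I^*(j)=I(\lfloor j/M\rfloor)$ is nondecreasing and superadditive. Let $\BB_h$ be the space of formal series $\sum_{j\ge-h}b_jX^j$, whose coefficients are functions of $c$ with $b_j\in\PP_{I^*(j+h)}$. Then $\BB_h\subset\BB_{h+1}$ and $\BB_h\BB_{h'}\subset\BB_{h+h'}$. If a series in $\BB_h$ has only positive exponents, its $p$-th power lies in $\BB_h$ too, because $b_j^p\in\PP_{I^*(j+h)}\subset\PP_{I^*(pj+h)}$.

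The coefficient of $\pi^{jw(\om_i)}$ in $u_i^{\binom ci}$ is a constant times an integer-valued polynomial in $c$, of degree $ij\le jI^*(w(\om_i))\le I^*(jw(\om_i))$. Hence, $\varpi_c/\pi=1+\sum_{j\ge1}b_j\pi^j$ lies in $\BB_0$, as a series in $\pi$. By reversion of series,
$$x^l=\varpi_c^{-l}\Big(1+\sum_{j\ge1}Q_{l,j}(b_1,\dots,b_j)\varpi_c^j\Big),$$
where $Q_{l,j}$ has integer coefficients and is homogeneous of degree $j$ when $b_i$ is given degree $i$. Therefore $x^l\in\BB_l$, as a series in $\varpi_c$.

Let $h=M'D$. The entries of level $r$ of $\iota(A)$ lie in $\BB_{rh}$. By (\ref{recursion}) and induction, so do those of $B$ and $C$. Thus, the entries of level $r$ of $B_0$ lie in $\PP_{I^*(rh)}$, and $I^*(rh)=I(rD)$ because $(2p-1)rD<M$. By (\ref{super}), this property of $B_0$ is inherited by products of its Frobenius conjugates.
\end{proof}

\subsection{Extension to the plane}
Items b) and c) of Lemma \ref{family} show that, in each entry, there are exactly as many unknowns as conditions.

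\begin{proposition}\label{extension}
Let $A\in U_n(k[t])$ be pointed and of slope $\le D$. In time polynomial in $n,D,p,d$, we can compute a strictly upper triangular matrix $Z_A$ over $\Fp$, and a matrix $\tilde A\in U_n(k[t,s])$ of slope $\le D$, such that
$$\tilde A(t,0)=A,\qquad\tilde A(0,s)=\AH(sZ_A),\qquad\Phi_{\varpi_c}(\tilde A)=1\ \text{ for all }c\ge0.$$
\end{proposition}

\begin{proof}
Suppose that $\tilde A$ and $Z_A$ have been found in levels $<r$, so that the three conditions hold in these levels, and let the other entries above the diagonal be zero. For $j-i=r$, set provisionally $\tilde A_{ij}=A_{ij}+\AH(sZ_A)_{ij}$. This polynomial has degree at most $rD$. By Lemmas \ref{frobenius} b) and \ref{family} c), the function $c\mapsto\Phi_{\varpi_c}(\tilde A)_{ij}$ is $\Fp$-valued and lies in $\PP_{I(rD)}$. By Lemma \ref{family} b), it equals $-\langle f,\varpi_c\rangle$ for a unique $f\in W_{rD}$. We add $f$ to $\tilde A_{ij}$, and we take the coefficient of $s$ in $f$ as $(Z_A)_{ij}$. By Lemma \ref{frobenius} a), the three conditions now hold in level $r$.

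To find $f$, we evaluate the function at $c=0,\dots,I(rD)$, using Lemma \ref{frobenius} c), and we solve a square linear system over $\Fp$.
\end{proof}

Let $\mathbf A$ be the direct sum of all the pointed matrices in $U_n(k[t])$ of slope $\le D$. It is only used in the proofs. Let $\tilde{\mathbf A}$ and $g$ be the corresponding direct sums of the matrices $\tilde A$ and $\AH(Z_A)$.

\begin{proposition}\label{true}
We have $G(\tilde{\mathbf A})=G(\mathbf A)$. In particular, $g\in G(\mathbf A)$.
\end{proposition}

\begin{proof}
The group $G(\tilde{\mathbf A})$ contains $G(\mathbf A)$, and it contains $g$ by Lemma \ref{cyclic}. Let $\psi=\chi_f$ be one of its characters, with $f\in k[t,s]$ reduced. By Corollary \ref{degree}, Lemma \ref{cyclic} and Lemma \ref{frobenius} d),
\begin{equation}\label{three}
\deg f\le\Delta,\qquad f(0,s)=\psi(g)s,\qquad\langle f,\varpi_c\rangle=0\ \text{ for all }c.
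\end{equation}
If $\psi$ vanishes on $G(\mathbf A)$, then $f(t,0)=0$. Hence $f\in W_\Delta$, and $f=0$ by Lemma \ref{family} b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{generators}]
Suppose first that $a\le\Delta$. Choose $\xi\in k$ of trace $1$, and consider
$$\varpi_0=\pi(1-\xi\pi^M),\qquad\varpi'_0=\varpi_0\big(1-a^{-1}\beta\pi^{w(t^a)}\big).$$
Both satisfy (\ref{admissible}), by (\ref{pairing}). They yield two elements $g,g'\in G(\mathbf A)$, and we put $\bar\gamma=g'g^{-1}$. Each component of $\bar\gamma$ is computed in polynomial time by Proposition \ref{extension}.

If $rD<a$, then $w(t^a)\ge M(rD+1)>rM'D$. By Lemma \ref{frobenius} c) and (\ref{pairing}), the two runs of Proposition \ref{extension} coincide up to level $r$. Thus, the components of $\bar\gamma$ vanish in these levels.

Let $\psi=\chi_f$ be a character of $G(\mathbf A)$, with $f\in k[t]$ reduced of degree at most $a$. By Proposition \ref{true}, $\psi$ is represented in the two runs by reduced polynomials $\tilde f,\tilde f'\in k[t,s]$. They restrict to $f$ on $s=0$, and each satisfies (\ref{three}) for its own run. By (\ref{mahler}), both pair trivially with all the $u_i$. Lemma \ref{family} a), applied to $\tilde f'-\tilde f$, gives $\tilde f'-\tilde f=\psi(\bar\gamma)s$. Applied to $\tilde f'$, it shows that all monomials of $\tilde f'$ have weight at most $w(t^a)$. Since $w(t^a)\equiv-1\pmod p$, Lemma \ref{curve} and (\ref{pairing}) give
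$$0=\langle\tilde f',\varpi_0'\rangle-\langle\tilde f,\varpi_0\rangle=-\psi(\bar\gamma)+\Tr(\beta f_a).$$
So a) holds for the characters of $G(\mathbf A)$.

It remains to lift $\bar\gamma$ to $\Gamma_k$. Let $V$ be the space of reduced polynomials that give characters of $G(\mathbf A)$. By duality, $\ker\rho_{\mathbf A}$ maps onto the group $V^\perp$ of $\Fp$-linear forms on the reduced polynomials that vanish on $V$. We have just seen that there is a linear form that agrees with $\bar\gamma$ on $V$, and with $f\mapsto\Tr(\beta f_a)$ in degrees at most $a$. We take as $\gamma_{a,\beta}$ a lift of $\bar\gamma$ that induces this form.

Finally, let $a>\Delta$. The forms $f\mapsto\Tr(\beta f_a)$ lie in $V^\perp$ by Corollary \ref{degree}, and they tend to zero. We lift them by a continuous section of the surjection of profinite groups $\ker\rho_{\mathbf A}\to V^\perp$, sending $0$ to $1$. For these elements a), b), c) are obvious.
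\end{proof}

\section{Gluing along tame extensions}

Let $k_m$ be the extension of degree $m$ of $k$ in a fixed algebraic closure. We build these fields as tensor products of fixed towers of prime power degree, so that all inclusions between them are explicit and compatible.

A \emph{tame pair} is a pair $\la=(m,N)$ of positive integers prime to $p$, such that $k_m$ contains the $N$-th roots of unity. Its \emph{size} is $mN$. Tame pairs are ordered by divisibility, and they are closed under gcd, denoted by $\wedge$, and under lcm. Let $R_\la=k_m[t^{1/N}]$, and let $\Omega_\la$, $\Gamma_\la$ be the field $\Omega_{k_m}$ and the group $\Gamma_{k_m}$ for the variable $t^{1/N}$. If $\mu\le\la$, then $\Omega_\mu\subset\Omega_\la$, and we denote by $r_\mu\colon\Gamma_\la\to\Gamma_\mu$ the restriction.

We fix $n$ and $D$. A \emph{matrix over $\la$} is a pointed $A\in U_n(R_\la)$ whose entries of level $r$ have degree at most $rD$ in $t$; the pair $\la$ is considered as part of the data. We write also $\rho_A$ for the induced representation of $\Gamma_{\la'}$, when $\la'\ge\la$.

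\begin{theorem}\label{gluing}
Let $A_1,\dots,A_l$ be matrices over $\la_1,\dots,\la_l$, and let $\Lambda$ be the lcm of these pairs. We can compute generators of the image of $\Gamma_\Lambda$ under $(\rho_{A_1},\dots,\rho_{A_l})$ in time polynomial in $l,n,D,p,d$ and the sizes of the $\la_j$.
\end{theorem}

The size of $\Lambda$ may be superpolynomial, so we cannot apply Theorem \ref{generators} to $\Gamma_\Lambda$. We shall enlarge the family of matrices until all relations between them are visible over small pairs.

\begin{lemma}\label{retractions}
For every tame pair $\la$ there are homomorphic sections $s_\mu$ of $r_\mu\colon\Gamma_\la\to\Gamma_\mu$, for all $\mu\le\la$, with the following properties.
\begin{itemize}
\item[a)] The endomorphisms $e_\mu=s_\mu r_\mu$ satisfy $e_\mu e_\nu=e_{\mu\wedge\nu}$.
\item[b)] For every matrix $A$ over $\la$ there is a matrix $A^\mu$ over $\mu$ with $\rho_{A^\mu}=\rho_As_\mu$. It can be computed in time polynomial in $n,D,p,d$ and the size of $\la$.
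\end{itemize}
\end{lemma}

\begin{proof}
Let $\la=(m,N)$ and $y=t^{1/N}$. We apply Theorem \ref{generators} to $k_m$, $n$, $ND$ and the variable $y$. For a fixed $a$, say that $\gamma\in\Gamma_\la$ has \emph{leading term} $\beta$ if it satisfies item a) of that theorem.

The group $T=\Gal(k_m(y)/k(t))$ acts on $k_m((y))$ and preserves each $\Omega_\mu$. For $\theta\in T$ and $\gamma\in\Gamma_\la$, put $\partial_\theta\gamma=\theta\gamma\theta^{-1}\gamma^{-1}$. Since $\theta Y_A=Y_{\theta A}$, we have $\rho_A(\theta\gamma\theta^{-1})=\rho_{\theta^{-1}A}(\gamma)$. Thus, if $\gamma$ has leading term $\beta$, then $\partial_\theta\gamma$ has leading term $(\zeta^{-a}-1)\beta$ when $\theta$ is the substitution $y\mapsto\zeta y$, and $(\theta-1)\beta$ when $\theta$ acts only on the constants.

Let $\Fr$ generate $\Gal(k_m/k)$. As $p\nmid m$, we have $k_m=\bigoplus_{b\mid m}k^{(b)}$, where $k^{(b)}$ is the kernel of the $b$-th cyclotomic polynomial evaluated at $\Fr$. For $m'\mid m$, the summands with $b\mid m'$ add up to $k_{m'}$. Choose an $\Fp$-basis of each summand. To $a$ prime to $p$ and a basis element $\beta\in k^{(b)}$ we attach the \emph{label} $(b,N_a)$, where $N_a=N/\gcd(a,N)$. We also attach to them the following elements of $T$:
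\begin{itemize}
\item for each prime $\ell\mid N_a$, a substitution $y\mapsto\zeta y$ of order $N/N_{[\ell]}$, where $N_{[\ell]}$ is the largest divisor of $N$ with $v_\ell(N_{[\ell]})<v_\ell(N_a)$;
\item for each prime $\ell\mid b$, the automorphism $\Fr^{m_{[\ell]}}$, where $m_{[\ell]}$ is the largest divisor of $m$ with $v_\ell(m_{[\ell]})<v_\ell(b)$.
\end{itemize}
In the first case $\zeta^a\ne1$, and in the second $\Fr^{m_{[\ell]}}-1$ is invertible on $k^{(b)}$. Apply all the corresponding operators $\partial_\theta$ to $\gamma_{a,\beta^*}$, beginning with the substitutions. For a suitable $\beta^*\in k_m$, found by linear algebra, the result $\eta_{a,\beta}$ has leading term $\beta$.

The $\eta_{a,\beta}$ form a basis of $\Gamma_\la$. They inherit items b), c) of Theorem \ref{generators}, because each of them is a product of at most $mN$ $T$-conjugates of $\gamma_{a,\beta^*}^{\pm1}$. Let $\mu=(m',N')\le\la$. If the label of $\eta_{a,\beta}$ does not divide $\mu$, one of the chosen $\theta$ fixes $R_\mu$, hence $\Omega_\mu$, and so $r_\mu(\eta_{a,\beta})=1$. The other $\eta_{a,\beta}$ restrict to a basis of $\Gamma_\mu$, as their leading terms show; here we use that $p\nmid m/m'$. We define $s_\mu$ by sending this basis back to the $\eta_{a,\beta}$. Then a) is clear.

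To prove b), we need a matrix $B$ over $\mu$ with $\rho_B(\eta)=\rho_A(\eta)$, for all basis elements $\eta=\eta_{a,\beta}$ whose label divides $\mu$. We construct it level by level. In level $r$ both sides vanish when $a>rND$. The map $f\mapsto(\chi_f(\eta_{a,\beta}))_{a\le rND}$, defined on the reduced $f\in R_\mu$ of degree at most $rD$ in $t$, is block triangular with invertible diagonal blocks. By (\ref{central}), we can compute its matrix, and we can choose each entry of level $r$ of $B$ so that the remaining equalities hold.
\end{proof}

Let $\cS$ be a finite family of matrices over pairs $\le\Lambda$. We say that it is \emph{closed} if, for every $A\in\cS$ over $\la$, it contains $A^\mu$ for all $\mu<\la$. We put $A^\la=A$. Let $\mathcal L$ be the set of pairs that occur in a closed family, and let $\cS_\la$ be the set of its members over pairs $\le\la$. The correction process in the next proof is modelled on Moore's proof that simplicial groups are Kan complexes.

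\begin{proposition}\label{helly}
Let $\cS$ be closed. A tuple $(h_A)_{A\in\cS}$ lies in the image of $\Gamma_\Lambda$ if and only if, for every $\la\in\mathcal L$, the tuple $(h_A)_{A\in\cS_\la}$ lies in the image of $\Gamma_\la$.
\end{proposition}

\begin{proof}
The condition is clearly necessary. Assume that it holds. We construct elements $\sigma_\la\in\Gamma_\la$, for $\la\in\mathcal L$, compatible under restriction and such that $\rho_A(\sigma_\la)=h_A$ for all $A\in\cS_\la$.

Suppose this is done for the pairs $\mu_1,\mu_2,\dots$ less than $\la$, listed so that smaller pairs come first. Choose $\sigma^{(0)}\in\Gamma_\la$ with the prescribed image on $\cS_\la$, and define
$$\sigma^{(i)}=\sigma^{(i-1)}z_i,\qquad z_i=s_{\mu_i}\big(r_{\mu_i}(\sigma^{(i-1)})^{-1}\sigma_{\mu_i}\big).$$
We claim that $\sigma^{(i)}$ restricts to $\sigma_{\mu_j}$ for all $j\le i$. This is clear for $j=i$. If $j<i$, the pair $\nu=\mu_i\wedge\mu_j$ precedes $\mu_i$, so $r_\nu(z_i)=1$ by induction. Hence $e_{\mu_j}(z_i)=e_{\mu_j}e_{\mu_i}(z_i)=e_\nu(z_i)=1$, and the claim follows.

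We claim also that $\rho_{A^\mu}(\sigma^{(i)})=h_{A^\mu}$, for all $A\in\cS$ over $\la$ and all $\mu\le\la$. In fact, with $\nu=\mu\wedge\mu_i$, we have by induction
$$\rho_{A^\mu}(z_i)=\rho_A(e_\mu e_{\mu_i}z_i)=\rho_{A^\nu}(z_i)=\rho_{A^\nu}(\sigma^{(i-1)})^{-1}\rho_{A^\nu}(\sigma_{\mu_i})=1.$$
By the two claims, the last $\sigma^{(i)}$ can be taken as $\sigma_\la$.

If $\Lambda\notin\mathcal L$, we run the same process in $\Gamma_\Lambda$, starting with $1$ and letting $\mu_i$ go through $\mathcal L$. By the first claim, the result restricts to every $\sigma_\la$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gluing}]
We close the family $A_1,\dots,A_l$ by Lemma \ref{retractions}. Each $A_j$ produces one matrix for each strictly decreasing chain that starts at $\la_j$. The number of chains starting at a pair of size $S\ge2$ is at most $S^3$, because by induction it is at most $1+S^3\big((\sum_{i\ge1}i^{-3})^2-1\big)$. Thus the closed family $\cS$ has polynomial size.

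For each $\la\in\mathcal L$, Theorem \ref{generators} gives generators of the image $G_\la$ of $\Gamma_\la$ on $\cS_\la$. We add the pairs of $\mathcal L$ one at a time, smaller pairs first. The matrices over the pairs added so far form a closed family. Hence, by Proposition \ref{helly}, when we add $\la$ the new image of $\Gamma_\Lambda$ is the fibre product of the old image and $G_\la$, over their common projection to the matrices over pairs $<\la$. It is generated by lifts of the old generators and by the kernel of the projection of $G_\la$. In groups of unitriangular matrices over $\Fp$, such lifts and kernels are computed in polynomial time by sifting \cite{Luk}. At the end we project to $A_1,\dots,A_l$.
\end{proof}

\section{Computation of Galois groups and prime decomposition in splitting fields}

Let $K$ be a local field with residue field $\F_q$ of characteristic $p$. In characteristic zero, $K$ is given by an Eisenstein polynomial of degree $e$ over an unramified field. Let $F\in\OO_K[X]$ be monic and separable of degree $n$. In this section, \emph{polynomial time} means deterministic time polynomial in $n$, $v_K(\disc F)$, $p$, $\log q$ and, in characteristic zero, $e$.

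Factorization over finite fields and the construction of their extensions are deterministic and polynomial when $p$ is counted in this way \cite{Ber,Sho}. Hence, the local factorization algorithms \cite{CG,Pau,GMN,GNP,BNS} provide in polynomial time, for each irreducible factor of $F$, the residual degree of the field it defines and an Eisenstein polynomial for this field over its maximal unramified subfield.

\subsection{The tame part}

\begin{lemma}\label{tame}
Let $G$ be the Galois group of an irreducible separable polynomial of degree $n$ over $K$. Every element of $G$ of order prime to $p$ has order at most $n^3$.
\end{lemma}

\begin{proof}
Consider first a permutation group $H$ of degree $p^a$, with a transitive normal $p$-subgroup $Q$. We claim that any $\sigma\in H$ of order prime to $p$ has order at most $p^a$. If $a>0$, let $V\ne1$ be the $p$-torsion of the centre of $Q$; it is semiregular and normal in $H$. By induction, a power of $\sigma$ with exponent at most $p^a/|V|$ fixes all $V$-orbits. A further power, with exponent at most $|V|$, centralizes $V$. It acts on each orbit as an element of $V$, so it is trivial.

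Let $P\subset G$ be the wild inertia group, with $n_0$ orbits of length $p^a$, and let $G_1$ be the kernel of the action of $G$ on the set of these orbits. Then $G/G_1$ is the group of the normal closure of a tame extension, of degree $n_0=e_0f_0$. This extension is obtained from the unramified one of degree $f_0$ by adjoining an $e_0$-th root of $c\pi_K$, with $c$ a root of unity. Adjoining all $e_0$-th roots of $c$ and of $\pi_K$, we see that $|G/G_1|\le f_0e_0^3\le n_0^3$.

The group $H$ induced by $G_1$ on a $P$-orbit is metacyclic modulo the image of $P$. By the claim, the part of $|H|$ prime to $p$ is at most $p^{2a}$. This number does not depend on the orbit, so it kills every element of $G_1$ of order prime to $p$. The lemma follows, since $n_0^3p^{2a}\le n^3$.
\end{proof}

\subsection{Equal characteristic}
Let $K=\F_q((1/t))$. Let $p^\kappa$ be the least power of $p$ with $p^\kappa\ge n^3$. We apply section 4 with $k$ the extension of $\F_q$ of degree $p^\kappa$. For a tame pair $\la=(m,N)$, let $K_\la=k_m((t^{-1/N}))$. The group $T_\la=\Gal(K_\la/K)$ acts on $R_\la$. It is generated by the $q$-th power map $\phi$ on the constants, and a substitution $\tau\colon t^{1/N}\mapsto\zeta t^{1/N}$ of order $N$.

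\begin{proposition}\label{model}
Let $L$ be the field defined by an irreducible factor of $F$. In polynomial time we can find a tame pair $\la$ of size at most $n^9$, and a pointed unitriangular matrix $A$ over $R_\la$, such that $L\otimes_KK_\la$ has a basis $\mathbf b$, written as a column, with $\varphi(\mathbf b)=A\mathbf b$. The module $L^0$ spanned by $\mathbf b$ over $R_\la$ is a $T_\la$-stable subalgebra. Its multiplication table and the action of $T_\la$ are computed in polynomial time as well.
\end{proposition}

\begin{proof}
We try all $m_0,N\le n^3$ prime to $p$. Let $z=t^{-1/N}$ and $K'=\F_{q^{m_0}}((z))$. By Lemma \ref{tame}, for one of these choices the Galois group of $L\otimes K'$ over $K'$ is a $p$-group: take for $N$ the order of tame inertia, and for $m_0$ the part prime to $p$ of the order of $\phi$, in the tame quotient of the Galois group of the factor.

The map $\varphi$ preserves the lattice $\mathcal M=\OO_L\otimes\OO_{K'}$. Its determinant has valuation $\delta=\frac{p-1}2v_z(\disc\OO_L)$, which is polynomially bounded. Under the equivalence between \'etale $\varphi$-modules and representations over $\Fp$ \cite[\S A1.2]{Fon}, the algebra $L\otimes K'$ corresponds to the permutation representation. So, for a good choice of $m_0,N$, every nonzero quotient of this module has a nonzero $\varphi$-fixed vector. A fixed vector has the form $z^{-h}b$, with $b$ primitive in the lattice and
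\begin{equation}\label{fixed}
\varphi(b)=z^{(p-1)h}b,\qquad0\le(p-1)h\le\delta.
\end{equation}
For each $h$, equation (\ref{fixed}) modulo $z^r$ is a linear system over $\Fp$. If $r>2\delta$, a primitive solution with error $\epsilon$ is congruent modulo $z^{r-\delta}$ to an exact one; the correction is the fixed point of the contraction $b'\mapsto z^{-(p-1)h}(\epsilon+\varphi(b'))$ of $z^{r-\delta}\mathcal M$. We pass to $\mathcal M/\OO_{K'}b$ and repeat, losing at most $\delta$ digits each time. If some step has no solution we discard $(m_0,N)$.

Otherwise we get, to any polynomial precision, a basis of $\mathcal M$ in which $\varphi$ is triangular. Dividing each vector by its $z^h$, the matrix of $\varphi$ becomes unitriangular, with poles of order at most $2\delta$. The change of basis $C$ of section \ref{secfrob}, for $\varpi=z$, turns it into a matrix $B$ of polynomials in $1/z$, of degree at most $2n\delta$.

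Let $m$ be the least multiple of $m_0$ such that $k_m$ contains the $N$-th roots of unity. Since $p^\kappa\ge N$, it is prime to $p$, and $m\le n^6$. Put $\la=(m,N)$. Extending the constants to $k_m$ raises $\Phi_z(B)$ to a power divisible by $p^\kappa\ge n$, so this matrix becomes $1$. Hence, $\varphi(Y_0)=B_0Y_0$ has a unitriangular solution over $k_m$, which we find level by level. The matrix $A=\varphi(Y_0)^{-1}BY_0$ is pointed, and it is the matrix of $\varphi$ in a basis $\mathbf b$.

Each of the columns $(1)$, $\mathbf b\otimes\mathbf b$ and $\theta(\mathbf b)$, for $\theta\in T_\la$, satisfies an equation $\varphi(\mathbf b')=A'\mathbf b'$ with $A'$ unitriangular over $R_\la$. By Lemma \ref{local} b), their coordinates in the basis $\mathbf b$ are polynomials in $1/z$. All changes of basis and their inverses have poles of polynomial order, so these coordinates are determined exactly by approximations of polynomial precision.
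\end{proof}

The algebra $L^0/t^{1/N}L^0$ has a basis fixed by $\varphi$, so it is a product of $[L:K]$ copies of $k_m$. Let $X_L$ be the set of its $k_m$-algebra homomorphisms to $k_m$. We identify each of them with the image $\mathbf y$ of $\mathbf b$, a column over $\Fp$, and we find them by diagonalizing the multiplication table. Each one lifts uniquely to a homomorphism of $R_\la$-algebras $\epsilon\colon L^0\to k_m[[t^{1/N}]]$, namely $\mathbf b\mapsto Y_A\mathbf y$. Thus $\gamma\in\Gamma_\la$ acts on $X_L$ by $\mathbf y\mapsto\rho_A(\gamma)\mathbf y$. An element $\theta\in T_\la$ acts by $\epsilon\mapsto\theta\epsilon\theta^{-1}$, which we compute modulo $t^{1/N}$.

Do this for all the irreducible factors of $F$, with fields $L_j$, pairs $\la_j$ and matrices $A_j$. Let $\Lambda$ be the lcm of the $\la_j$, and let $X$ be the disjoint union of the sets $X_{L_j}$. To fix $\tau\in T_\Lambda$, we choose for each prime $\ell$ a root of unity whose order is the highest power of $\ell$ dividing one of the $N_j$. Then the action of $\tau$ and $\phi$ on each $X_{L_j}$ is computed inside $T_{\la_j}$.

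\begin{proposition}\label{identify}
There is a bijection between $X$ and the roots of $F$, under which the wild inertia group is the image $P$ of $\Gamma_\Lambda$, the inertia group is $\langle P,\tau\rangle$, the Galois group is $\langle P,\tau,\phi\rangle$, and $\phi$ is a Frobenius element.
\end{proposition}

\begin{proof}
Let $Q$ be the field of fractions of $R_\Lambda$. By Galois descent, the $T_\Lambda$-invariants of $\prod_jL_j^0\otimes Q$ form an \'etale algebra $\mathcal A$ over $\F_q(t)$, with $\mathcal A\otimes K=\prod_jL_j$. The set $X$ is the set of homomorphisms $\mathcal A\to\Omega_\Lambda$, with the natural action of $\Gal(\Omega_\Lambda/\F_q(t))=\Gamma_\Lambda\rtimes T_\Lambda$. The place at infinity has a unique extension to $Q$, with inertia group $\langle\tau\rangle$. This place is totally ramified in $\Omega_\Lambda/Q$, because every nonzero character of $\Gamma_\Lambda$ is ramified there. Hence, the decomposition group at infinity is the whole of $\Gamma_\Lambda\rtimes T_\Lambda$, and the proposition follows.
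\end{proof}

After padding the $A_j$ with identity blocks and taking a common $D$, Theorem \ref{gluing} computes generators of $P$ in polynomial time. This settles the case of equal characteristic.

\subsection{Mixed characteristic}\label{secmixed}
We use the following result of Deligne \cite[\S\S1--3]{Del}.

\begin{theorem}\label{deligne}
Let $K'$ be a finite extension of $\Q_p$, with ramification index $e'$, residue field $k'$ and uniformizer $\pi'$, and let $E'=k'((u))$. Identify $\OO_{K'}/p$ with $k'[u]/u^{e'}$ by $\pi'\mapsto u$, and likewise for the unramified extensions. There is an isomorphism $G_{K'}/G_{K'}^{e'}\simeq G_{E'}/G_{E'}^{e'}$, compatible with the action on residue fields. Under it, an extension fixed by $G_{K'}^{e'}$, given by an Eisenstein polynomial $X^l+\pi'\sum a_iX^i$ over an unramified extension, corresponds to the one given by $X^l+u\sum\tilde a_iX^i$, where $\tilde a_i$ is any lift of $a_i$ modulo $p$.
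\end{theorem}

Let $K$ have characteristic zero, and let $I\subset G$ be the inertia and Galois groups of $F$. We look for an extension of $K$ of polynomial degree that preserves these groups, and over which Theorem \ref{deligne} applies to $F$.

Let $\ell$ be the least prime greater than $n+2$, and let $K_0/K$ be unramified of degree $\ell$. Since $\ell\nmid|G|$, the groups of $F$ over $K_0$ are still $I$ and $G$. For a uniformizer $\pi_0$ of $K_0$, let $K_i=K_0(\pi_0^{1/p^i})$. Its absolute ramification index is $e_i=ep^i$. Put $r=\lfloor1+2\log_pn\rfloor$, so that $p^r\le pn^2$.

\begin{lemma}\label{tower}\quad
\begin{itemize}
\item[a)] For any $\pi_0$, the group $G_{K_r}^{e_r}$ fixes the roots of $F$.
\item[b)] Let $\beta$ run through $0$ and lifts of an $\Fp$-basis of the residue field of $K_0$. For at least one of the uniformizers $\pi_0=\pi_K(1+\beta\pi_K)$, the inertia and Galois groups of $F$ over $K_r$ are $I$ and $G$.
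\end{itemize}
\end{lemma}

\begin{proof}
An extension of $K_0$ of degree at most $n$ has a different of valuation less than $1+e\log_pn$ \cite[III, \S6]{Ser}. By (\ref{different}), $G_{K_0}^u$ fixes the roots of $F$ for $u>e_0\xi_0$, where $\xi_0=1+2\log_pn$. The extension $K_i/K_{i-1}$ has prime degree, so it has a single break, equal to $e_i/(p-1)$ by (\ref{different}). Therefore \cite[Appendix]{Del},
$$G_{K_{i-1}}^u\cap G_{K_i}=G_{K_i}^{\psi(u)},\qquad\psi(u)=\max(u,\,pu-e_i).$$
Hence $G_{K_i}^u$ fixes the roots for $u>e_i\xi_i$, where $\xi_i=\max(\xi_{i-1}/p,\,\xi_{i-1}-1)$. We have $\xi_i=\xi_{i-1}-1$ if $\xi_{i-1}\ge2$, and $\xi_i<1$ otherwise. Thus $\xi_r<1$, and this proves a).

Let $\mathcal N$ be the field generated over $K_0$ by the roots of $F$ and all roots of unity. The group $\Gal(\mathcal N/K_0(\zeta_p))$ has at most $n+2$ independent characters: at most $v_p(n!)\le n-1$ come from the roots of $F$, two from the roots of unity of $p$-power order, and one from the unramified extension. By Kummer theory, the elements of $K_0^*$ that become $p$-th powers in $\mathcal N$ span a space of dimension at most $n+2$ modulo $p$-th powers. The units $1+\beta\pi_K$ span a space of dimension at least $\ell$, because the $p$-th power of a principal unit is $1$ modulo $\pi_K^2$. So one of our $\pi_0$ is not a $p$-th power in $\mathcal N$. Then $X^{p^r}-\pi_0$ is irreducible over $\mathcal N$, and $K_r$ is linearly disjoint from $\mathcal N$ over $K_0$. Since $\mathcal N$ contains the maximal unramified extension, b) follows.
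\end{proof}

For each $\pi_0$ of item b), we factor $F$ over $K_r$, transfer the factors to characteristic $p$ by Theorem \ref{deligne}, and compute their groups $I'\subset G'$. The transferred fields have discriminants of polynomial valuation, by (\ref{different}). Up to a numbering of the roots, $I'\subset I$, $G'\subset G$ and $G'I=G$, because $K_r/K_0$ is totally ramified. Therefore, any choice that maximizes $|I'|$ gives $I'=I$ and $G'=G$. A Frobenius element over $K$ is obtained by raising the one we found to the inverse of $\ell$ modulo $|G|$.

This completes the proof of our main result.

\begin{theorem}\label{main}
There is a deterministic algorithm that, given a local field $K$ with residue field $\F_q$ of characteristic $p$, and a monic separable polynomial $F\in\OO_K[X]$ of degree $n$, computes generators of groups $P\subset I\subset G\subset S_n$ and an element $\phi\in G$. For some numbering of the roots of $F$, these are the wild inertia group, the inertia group, the Galois group and a Frobenius element. The running time is polynomial in $n$, $v_K(\disc F)$, $p$, $\log q$ and, in characteristic zero, $[K:\Q_p]$.
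\end{theorem}

\begin{corollary}
Let $F\in\Z[X]$ be monic and separable, and let $p$ be a prime. The decomposition and inertia groups at $p$ of the splitting field of $F$, up to simultaneous conjugacy in $S_n$, can be computed in deterministic time polynomial in $p$ and the size of $F$. So can the ramification index $|I|$ and the residual degree $|G/I|$ of $p$ in this field.
\end{corollary}

\section{Computational issues}

\subsection{Outline of the algorithm}\quad

\noindent INPUT: A local field $K$ and a monic separable polynomial $F\in\OO_K[X]$.

\noindent OUTPUT: Generators of $P\subset I\subset G\subset S_n$, and a Frobenius element.

\st1 If $K$ has characteristic $p$, factor $F$. Otherwise, FOR every uniformizer of Lemma \ref{tower} b), factor $F$ over $K_r$, transfer the factors to characteristic $p$, and carry out steps 2--5.

\st2 FOR every factor, compute a tame pair, a pointed matrix, and the set $X_L$ with the action of $\tau$ and $\phi$ (Proposition \ref{model}).

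\st3 Close the family of matrices (Lemma \ref{retractions}).

\st4 FOR every tame pair $\la$ of the family, smaller pairs first, compute $G_\la$ by Proposition \ref{extension}, and form its fibre product with the group obtained so far.

\st5 Let the resulting matrices act on $X$, and adjoin $\tau$ and $\phi$.

\st6 In characteristic zero, keep a result with $|I|$ maximal, and correct its Frobenius element as in section \ref{secmixed}.

\subsection{Some remarks on the complexity}
The exponent of the running time is large. We have made no attempt to lower it, and the algorithm has not been implemented. For an irreducible polynomial, section 4 is not needed, and steps 3 and 4 reduce to one application of Theorem \ref{generators}.

If $p>n$ there is no wild ramification. The groups can then be written down from the classical description of tame extensions by radicals (see \cite[\S1.2]{Dor}), and one should use this instead of an algorithm whose cost is polynomial in $p$.

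The algorithm gives the first two ramification subgroups, $I$ and $P$, but not the whole filtration. We leave open whether the discriminant of the splitting field can also be computed in polynomial time.

\end{document}
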